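\documentclass[10pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Fil}{{\rm Fil}}
\newcommand{\ot}{\otimes}
\newcommand{\op}{\oplus}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\newcommand{\vphi}{\varphi}
\newcommand{\pf}{\noindent\textbf{Proof.} }

\newtheorem{notation}{Notation}[section]
\newtheorem{defn}[notation]{Definition}
\newtheorem{teo}[notation]{Theorem}
\newtheorem{lem}[notation]{Lemma}
\newtheorem{cor}[notation]{Corollary}
\newtheorem{prop}[notation]{Proposition}
\newtheorem{rem}[notation]{Remark}

\title{$K3$ SURFACES OVER FINITE FIELDS\\ THAT DO NOT LIFT TO THE WITT VECTORS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

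\begin{abstract}
\noindent We study the problem, left open by the lifting theorems of Deligne and Ogus, whether a $K3$ surface over a finite field $k$ has an algebraic lifting to the ring of Witt vectors $W(k)$. We show that the answer is negative in general, and we solve the problem completely in characteristic $p\geq 13$. A $K3$ surface over $\F_{p^f}$ has no such lifting if and only if $f$ is odd and the surface is superspecial with Picard number one over the ground field. Surfaces of this kind exist for every odd $f$ and every $p\geq 13$, with exactly two exceptions, $p=17$ and $p=23$. In particular, for every prime $p\geq 29$ there is a $K3$ surface over $\F_p$ that does not lift to $\Z_p$.\\
\\
Mathematics Subject Classification $2020$: Primary 14J28; Secondary 14G15; 14D15; 11H56
\end{abstract}

\section*{0 \, \,Introduction}

Deligne proved that every $K3$ surface over an algebraically closed field $k$ of characteristic $p$ has a projective lifting over a finite extension of $W(k)$ \cite{De}. Formal liftings exist over $W(k)$ itself. The extension enters when an ample line bundle has to be lifted along with the surface. For $p$ odd, Ogus showed that the deformation space of a primitively polarized $K3$ surface is smooth over $W(k)$, except for certain polarizations of the \textit{superspecial} surface \cite{Og1}. These exceptional polarized surfaces do not lift to $W(k)$ (see also \cite{LM}). But the superspecial surface has other polarizations, and so over an algebraically closed field of odd characteristic every $K3$ surface has a projective lifting to $W(k)$.

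Over a finite field one can use only the polarizations defined over that field. Ogus's result still settles the problem for all surfaces that are not superspecial, and ordinary surfaces even have a canonical lifting \cite{Ny}. What remains are the forms of the superspecial surface. Sch\"utt constructed a form over $\F_p$ with Picard number $21$ \cite{Sch}, and we will be concerned with the opposite extreme. Let us mention that $K3$ surfaces which do not lift together with a given group of automorphisms are well known \cite{DK}, \cite{EO}. To our knowledge, no $K3$ surface was known which fails to lift to the Witt vectors of its ground field when no extra structure is imposed.

The aim of this paper is to construct such surfaces and to determine, for $p\geq 13$, all the finite fields over which they exist (Th.~\ref{main}). The local obstruction is the one found by Ogus. The new point is to arrange that it applies to \textit{every} polarization defined over the ground field. We show that this happens exactly for superspecial surfaces of Picard number one over fields of odd degree, and that the degree of such a surface is $2p$, $6p$, $10p$ or $14p$ (Th.~\ref{char}).

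The crystalline Torelli theorem then turns the problem into a question on definite lattices of rank $21$ without roots. We study these lattices by embedding them in Niemeier lattices, a method applied to $K3$ surfaces by Nishiyama \cite{Nis} and Kond\=o \cite{Ko}. For all primes outside the list of Ogg \cite{Ogg}, the required lattice is cut out of the Leech lattice by means of a supersingular elliptic curve which is not defined over $\F_p$. Ten primes $p\geq 13$ belong to Ogg's list. For eight of them we use the Golay code instead, and for the other two we prove that no example exists. We do not decide the existence question for $p\leq 11$.

The paper is organized as follows. Section 1 contains the problem and the statements of the results. In Section 2 we collect what is needed on superspecial surfaces and derive a lifting criterion. In Section 3 we determine the action of Frobenius on a surface that does not lift. The examples are constructed in Section 4, with the help of a result on ternary lattices whose proof is postponed to Section 7. The primes $17$ and $23$ are excluded in Section 5, and Section 6 completes the proofs of the main results.

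\subsection*{Notation}

Throughout, $p$ is an odd prime, $q=p^f$, $k=\F_q$ and $\bar k$ is an algebraic closure of $k$. For a $K3$ surface $X$ over $k$ we set $\bar X=X\ot\bar k$ and $N={\rm Pic}(\bar X)$. The Frobenius element of ${\rm Gal}(\bar k/k)$ acts on $N$ by an isometry $\vphi$ of finite order. As $k$ is finite, ${\rm Pic}(X)=N^{\vphi}$, and the rank of this group is the \textit{Picard number} of $X$. The Hodge filtration of $H^2_{\rm dR}$ is denoted by $\Fil^{\bullet}$.

All lattices are even and non-degenerate. A \textit{root} of a positive definite lattice is a vector $r$ with $r^2=2$. We write $M(n)$ for the lattice $M$ with its form multiplied by $n$, and $\lan n\ran$ for the lattice spanned by one vector of square $n$. The discriminant group $\D(M)=M^{\vee}/M$ carries a quadratic form with values in $\Q/2\Z$, and $\D(M)_n$ is its part supported at the primes dividing $n$. We use freely the gluing of lattices along discriminant forms \cite{Ni2}. Our reference for the Golay code and for the Niemeier and Leech lattices is \cite{CS}.

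\section{The lifting problem}

In this Section we recall the results of Deligne and Ogus and state our theorems.

\begin{defn}
Let $X$ be a $K3$ surface over $k$ and let $\mathcal O$ be a complete discrete valuation ring of characteristic zero with residue field $k$. A \textbf{lifting} of $X$ over $\mathcal O$ is a smooth proper algebraic space over $\mathcal O$ whose special fiber is isomorphic to $X$ over $k$. We call $X$ \textbf{liftable} if it has a lifting over $W(k)$.
\end{defn}

\begin{defn}
A $K3$ surface is \textbf{superspecial} if its geometric Picard lattice has rank $22$ and determinant $-p^2$.
\end{defn}

\begin{teo}[\cite{De}, \cite{Og1} Section 2]\label{DO}
Let $X$ be a $K3$ surface over a perfect field of odd characteristic $p$, with ring of Witt vectors $W$. Let $\xi$ be a line bundle whose class is not divisible by $p$ in the geometric Picard group. Then the formal deformation space of $(X,\xi)$ is ${\rm Spf}\,W[[t_1,...,t_{20}]]/(F)$ for some power series $F$.
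\begin{enumerate}
\item If $c_1(\xi)\notin \Fil^2H^2_{\rm dR}(X)$, this space is formally smooth over $W$.
\item If $c_1(\xi)\in \Fil^2H^2_{\rm dR}(X)$, then $X$ is superspecial and the reduction of $F$ modulo $p$ defines an ordinary double point.
\end{enumerate}
\end{teo}

\noindent In \cite{Og1} superspecial surfaces are defined through their cohomology. The two definitions agree by the Tate conjecture \cite{Ch}, \cite{MP}.

The question that Th.~\ref{DO} leaves open is whether every $K3$ surface over $k$ is liftable. Our answer is the following.

\begin{teo}\label{main}
Let $p\geq 13$ and $q=p^f$. There exists a $K3$ surface over $\F_q$ which is not liftable if and only if
$$
f \mbox{ is odd}\qquad\mbox{and}\qquad p\neq 17,\,23.
$$
In the remaining cases every $K3$ surface over $\F_q$ has a projective lifting over $W(\F_q)$.
\end{teo}

The surfaces that do not lift have a simple description.

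\begin{teo}\label{char}
Let $p\geq 13$. A $K3$ surface $X$ over $\F_q$ is not liftable if and only if $f$ is odd and $X$ is superspecial of Picard number one. In this case the generator $h$ of ${\rm Pic}(X)$ satisfies $h^2=2dp$ with $d\in\{1,3,5,7\}$.
\end{teo}

\begin{cor}\label{ram}
Let $p\geq 13$ and let $\mathcal O$ be the ring of integers of a finite extension $K$ of $\Q_p$. There is a $K3$ surface over the residue field of $\mathcal O$ with no lifting over $\mathcal O$ if and only if $K/\Q_p$ is unramified of odd degree and $p\neq 17,23$.
\end{cor}

\section{Superspecial $K3$ surfaces}

In this Section we review the period and the symplectic automorphisms of the superspecial surface. Then we express liftability in terms of $N$ and $\vphi$.

\subsection{The period and the Torelli theorem}

Let $Y$ be a superspecial $K3$ surface over $\bar k$, for instance the Kummer surface of the square of a supersingular elliptic curve, and let $N={\rm Pic}(Y)$. We will use the following facts, for which we refer to \cite{Og1} and \cite{RS}.

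\begin{description}
\item[(a)] Up to isometry, $N$ is the only lattice of signature $(1,21)$ with $\D(N)\cong(\Z/p)^2$.
\item[(b)] The quadratic form $x^2/p \bmod p$ on the plane $N_0:=pN^{\vee}/pN\cong\D(N)$ is anisotropic. Hence $N_0\ot\bar k$ contains two isotropic lines, which are defined over $\F_{p^2}$ and are conjugate over $\F_p$.
\item[(c)] The map $c_1:N\ot\bar k\to H^2_{\rm dR}(Y)$ takes values in $\Fil^1$. Its kernel $K_Y$, the \textit{period} of $Y$, is one of these two lines.
\end{description}

\noindent Notice that an isometry of $N_0$ exchanges the two isotropic lines if and only if it is a reflection. An isometry of $N_0$ with a non-zero fixed vector is either a reflection or the identity.

\begin{teo}[\cite{Og2}]\label{torelli}
Let $p>3$ and let $Y$, $Y'$ be superspecial $K3$ surfaces over $\bar k$. An isometry ${\rm Pic}(Y)\to{\rm Pic}(Y')$ which respects the ample cones and the periods is induced by a unique isomorphism $Y'\to Y$.
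\end{teo}

\begin{lem}\label{F2}
For $\xi\in N$ we have $c_1(\xi)\in\Fil^2$ if and only if $\xi\in pN^{\vee}$. If $\xi\in pN^{\vee}\setminus pN$, then $c_1(\xi)$ spans $\Fil^2$, and $\xi^2$ is divisible by $p$ but not by $p^2$.
\end{lem}

\pf By (c) the image of $N\ot\bar k$ has dimension $21$, so it equals $\Fil^1$. Since $\Fil^2=(\Fil^1)^{\perp}$, the first assertion follows. The line $K_Y$ contains no non-zero element of $N_0$, and this together with (b) gives the second one. \qed

\begin{lem}\label{parity}
Let $X$ be a superspecial $K3$ surface over $\F_q$. Then $\vphi$ acts on $N_0$ as a reflection if and only if $f$ is odd.
\end{lem}

\pf The period is stable under the diagonal action of the Galois group on $N\ot\bar k$. So $\vphi$ exchanges the two isotropic lines exactly when the $q$-th power automorphism of $\bar k$ does. \qed

\subsection{Symplectic automorphisms}

\begin{prop}\label{sympl}
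Let $p\geq 13$. Let $g$ be an isometry of $N={\rm Pic}(Y)$ of finite order $m$ which preserves the ample cone and acts trivially on $N_0$. Set $\Omega=(N^g)^{\perp}$. Then $m\leq 8$, the group $\D(\Omega)$ is killed by $m$, and the following values hold:
$$
\begin{array}{c|cccccccc}
m&1&2&3&4&5&6&7&8\\ \hline
{\rm rk}\,N^g&22&14&10&8&6&6&4&4\\
|\D(\Omega)|=\det(1-g|\,\Omega)&1&2^8&3^6&2^{10}&5^4&6^4&7^3&2^9
\end{array}
$$
\end{prop}

\pf By Th.~\ref{torelli}, $g$ comes from an automorphism of $Y$ of order $m$, and by Lem.~\ref{F2} this automorphism is symplectic. For $p>11$ a $K3$ surface has no automorphism of order $p$ (\cite{DK}, Th.~2.1). A symplectic automorphism of order $m$ prime to $p$ satisfies $m\leq 8$, and it has the same number of fixed points as in characteristic zero (\cite{DK}, Th.~3.3). By the Lefschetz formula, $g$ acts on $(N\ot\Q)\op\Q^2$ like a permutation of cycle type
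$$
1^{24},\quad 1^82^8,\quad 1^63^6,\quad 1^42^24^4,\quad 1^45^4,\quad 1^22^23^26^2,\quad 1^37^3,\quad 1^22^14^18^2
$$
respectively. This gives ${\rm rk}\,N^g$ and $\det(1-g|\,\Omega)$.

It remains to compute $\D(\Omega)$. The lattice $\Omega\ot\Z_p$ is an orthogonal summand of $N\ot\Z_p$, and it is unimodular because $g$ acts trivially on $\D(N)$. For the other primes we pass to characteristic zero. The primitive sublattice $N^g$ has rank greater than $2$, so it is not contained in $pN^{\vee}$. Being generated by ample classes, it contains an ample class $\xi\notin pN^{\vee}$. By Lem.~\ref{F2} and Th.~\ref{DO} the deformation space of $(Y,\xi)$ is formally smooth over $W(\bar k)$. The same holds for the fixed locus of $g$ in it, since $p\nmid m$. Hence $(Y,\xi,g)$ lifts, and we obtain a complex $K3$ surface $Y_{\C}$ with a symplectic automorphism of order $m$. For every prime $r\neq p$ there is an equivariant isometry $H^2(Y_{\C},\Z_r)\cong N\ot\Z_r$. Over $\C$ the coinvariant lattice depends only on $m$ \cite{Ni1}, and for $m=2,...,8$ its discriminant group is
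$$
(\Z/2)^8,\ \ (\Z/3)^6,\ \ (\Z/2)^2\times(\Z/4)^4,\ \ (\Z/5)^4,\ \ (\Z/6)^4,\ \ (\Z/7)^3,\ \ \Z/2\times\Z/4\times(\Z/8)^2
$$
(see \cite{GS}). \qed

\subsection{A lifting criterion}

\begin{prop}\label{crit}
Let $X$ be a $K3$ surface over $k$. If $X$ is superspecial and $N^{\vphi}\subset pN^{\vee}$, then $X$ is not liftable. In all other cases $X$ has a projective lifting over $W(k)$.
\end{prop}

\pf Let $N'\subset N$ be the subgroup of classes $\xi$ with $c_1(\xi)\in\Fil^2$. It equals $pN^{\vee}$ if $X$ is superspecial (Lem.~\ref{F2}), and $pN$ otherwise (Th.~\ref{DO}). The group $N^{\vphi}$ is non-zero, primitive in $N$ and generated by ample classes. So, apart from the case in the statement, there is an ample class $\xi\in N^{\vphi}\setminus N'$. The deformation space of $(X,\xi)$ is then formally smooth over $W(k)$. It has a $W(k)$-valued point, and Grothendieck's existence theorem gives a projective lifting.

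Assume now that $X$ is superspecial, that $N^{\vphi}\subset pN^{\vee}$, and that $\mathcal X$ is a lifting over $W(k)$. The generic fiber of $\mathcal X$ is a smooth proper surface, hence it is projective. As $\mathcal X$ is regular, an ample line bundle on the generic fiber extends to a line bundle $\mathcal L$ on $\mathcal X$. The restriction of $\mathcal L$ to $X$ has positive square. We write its class as $n\xi$, with $n\neq0$ and $\xi\in N^{\vphi}$ primitive. Thus $\xi\in pN^{\vee}\setminus pN$.

The de Rham cohomology of the formal completion of $\mathcal X$ defines a filtration by direct summands on $H=H^2_{\rm cris}(\bar X/W(\bar k))$, and the crystalline class of $n\xi$ lies in $\Fil^1H$ (\cite{BO}, Section 3). Let $\omega$ be a generator of $\Fil^2H$. Then $\omega^2=0$ and $\xi\cdot\omega=0$. By Lem.~\ref{F2} we can write $\xi=u\omega+p\eta$ with $u\in W(\bar k)$ and $\eta\in H$. Therefore
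$$
\xi^2=(\xi-u\omega)^2=p^2\eta^2,
$$
which contradicts Lem.~\ref{F2}. \qed

\section{The action of Frobenius}

In this Section we assume $p\geq 13$ and we describe the Picard lattice of a surface which is not liftable.

\begin{prop}\label{rankone}
A $K3$ surface $X$ over $\F_q$ is not liftable if and only if $f$ is odd and $X$ is superspecial of Picard number one.
\end{prop}

\pf Suppose that $X$ is not liftable. By Prop.~\ref{crit}, $X$ is superspecial and $N^{\vphi}/pN^{\vphi}$ is a non-zero subspace of $N_0$ fixed by $\vphi$. In particular ${\rm rk}\,N^{\vphi}\leq2$. If $\vphi$ were trivial on $N_0$, Prop.~\ref{sympl} would give ${\rm rk}\,N^{\vphi}\geq4$. Hence $\vphi$ acts on $N_0$ as a reflection. So ${\rm rk}\,N^{\vphi}=1$, and $f$ is odd by Lem.~\ref{parity}.

Conversely, let $X$ be superspecial with $N^{\vphi}=\Z h$ and let $f$ be odd. Then $\vphi$ is a reflection on $N_0$. By Prop.~\ref{sympl}, applied to $\vphi^2$, the order of $\vphi$ is prime to $p$. Lift a non-zero fixed vector of $N_0$ to $pN^{\vee}$ and sum over the powers of $\vphi$. The result is a multiple of $h$ which lies in $pN^{\vee}\setminus pN$. Hence $h\in pN^{\vee}$, and we conclude by Prop.~\ref{crit}. \qed

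\begin{prop}\label{structure}
Let $X$ be a $K3$ surface over $\F_q$ which is not liftable. Let $h$ be the ample generator of $N^{\vphi}$ and set $L=h^{\perp}(-1)$.
\begin{enumerate}
\item $L$ is a positive definite lattice of rank $21$ without roots, and $\det L=h^2=2dp$ with $d\in\{1,3,5,7\}$.
\item If $d>1$, then $-p$ is a square modulo $d$. Moreover there are an isometry $g$ of $L$ of order $d$ and a vector $y\in L^{\vee}$, whose class generates $\D(L)_d$, such that
$$
y^2=\frac{2(d-1)}{d},\qquad g^iy-y\in L,\qquad y\cdot g^iy=-\frac2d\qquad(0<i<d).
$$
\end{enumerate}
\end{prop}

\pf Set $\psi=-\vphi$ and $g=\psi^2$. Then Prop.~\ref{sympl} applies to $g$, and we keep its notation $m$ and $\Omega$. On $N^g$ the isometry $\psi$ is the reflection in $h$.

\vspace{0.1cm}

\noindent\textit{Step 1: $m$ is odd.} Let $A=\D(\Omega)_2$. Since $N\ot\Z_2$ is unimodular, there is a $\psi$-equivariant isomorphism $A\cong\D(N^g)_2$. The endomorphism $1-\psi$ of $N^g$ has rank one, so $(1-\psi)A$ is cyclic and its order divides $m$. On the other hand, the order of $A/(1-\psi)A$ divides $\det(1-\psi|\,\Omega)$. Let $v_2$ be the $2$-adic valuation. The eigenvalues $\zeta$ of $\psi$ on $\Omega$ are roots of unity different from $\pm1$. If the order of $\zeta$ is a power of $2$, then $v_2(1-\zeta)=\frac12v_2(1-\zeta^2)$, and otherwise $v_2(1-\zeta)=0$. Hence
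$$
v_2(\det(1-\psi|\,\Omega))\leq\tfrac12v_2(\det(1-g|\,\Omega))=\tfrac12v_2(|A|).
$$
It follows that $|A|$ divides $m^2$. By the table in Prop.~\ref{sympl} this is false for $m=2,4,6,8$. So $m\in\{1,3,5,7\}$.

\vspace{0.1cm}

\noindent\textit{Step 2: the degree.} Let $N_{\pm}\subset N$ be the eigenlattices of the involution $\psi^m$, and set $R=N_-\cap\Omega$. We have $N_-\cap N^g=\Z h$, so $R$ is the orthogonal complement of $h$ in $N_-$. We look at one prime $r$ at a time.

If $r\nmid 2mp$, then $\Z_rh$ and $R\ot\Z_r$ are orthogonal summands of $N\ot\Z_r$, so they are unimodular. If $r=p$, then $R\ot\Z_p$ is an orthogonal summand of $\Omega\ot\Z_p$, so it is unimodular, while $p$ divides $h^2$ exactly once (Lem.~\ref{F2}). If $r=2$, then $\D(N_-)_2$ is killed by $2$, as for any eigenlattice of an involution of a unimodular lattice. Since $m$ is odd, $N_-\ot\Z_2=\Z_2h\op(R\ot\Z_2)$. Hence $h^2\equiv2\bmod4$, and $\D(R)_2$ is killed by $2$.

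Finally let $r=m>1$. Then $N_-\ot\Z_m$ is unimodular, which gives an isomorphism of quadratic forms
\begin{equation}\label{glue}
\D(\Z h)_m\cong\D(R(-1))_m.
\end{equation}
The isometry $g$ acts trivially on $\D(\Omega)\cong\D(N^g)_m$, so $(1-g)\Omega^{\vee}\subset\Omega$. By Prop.~\ref{sympl} the two lattices have the same index in $\Omega^{\vee}$, so they coincide. This property passes to the orthogonal summand $R\ot\Z_m$. Therefore $\D(R)_m\cong(\Z/m)^n$, where $n(m-1)={\rm rk}\,R$. By \eqref{glue} this group is cyclic, so $n\leq1$.

We set $d=1$ if $R=0$, and $d=m$ otherwise. Then $h^2=2dp$. Away from $p$ the groups $\D(L)$ and $\D(\Z h)$ are isomorphic. As $h\in pN^{\vee}$, the line $\Z_ph$ is an orthogonal summand of $N\ot\Z_p$, and so $\D(L)_p$ has order $p$. Thus $\det L=2dp$. There are no roots in $L$ because $h$ is ample.

\vspace{0.1cm}

\noindent\textit{Step 3: the lattice $R$.} Let $d>1$ and let $\zeta$ be a primitive $d$-th root of unity. The ring $\Z[\zeta]$ is principal, so we can identify $R(-1)$ with $\Z[\zeta]$ in such a way that $g$ is the multiplication by $\zeta$. The form becomes ${\rm Tr}(ax\bar x')$, with $a$ a totally positive element of $F=\Q(\zeta+\zeta^{-1})$. The discriminant group is $\Z[\zeta]/a\mathfrak d$, where $\mathfrak d$ is the different. In the same way the root lattice $A_{d-1}\subset\Z^d$, with the cyclic permutation of the coordinates, corresponds to an element $a_0$ such that $a_0\mathfrak d=(1-\zeta)$.

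By Step 2, $a/a_0$ is an integer of $F$ which divides $2$. For $d=3,5,7$ the prime $2$ is inert in $F$, and every totally positive unit of $F$ is a square. So $R(-1)$ is equivariantly isometric to $A_{d-1}$ or to $A_{d-1}(2)$. The first case is impossible because $L$ has no roots. In the second one we take
$$
y=(1,0,...,0)-\tfrac1d(1,...,1).
$$
This vector satisfies the stated relations and generates $\D(R(-1))_d$. Since $L\ot\Z_d$ is the orthogonal sum of $R(-1)\ot\Z_d$ and of the unimodular lattice $N_+(-1)\ot\Z_d$, it also lies in $L^{\vee}$ and generates $\D(L)_d$. The group $\D(\Z h)_d$ is generated by $h/d$, whose square is $2p/d$. Comparing with $y^2$ by means of \eqref{glue}, we see that $-p$ is a square modulo $d$. \qed

\section{Construction of surfaces that do not lift}

In this Section we go in the opposite direction. We first produce a surface from a definite lattice with a suitable isometry, and then we construct the lattices. We assume $p\geq13$ and $d\in\{1,3,5,7\}$.

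\subsection{From lattices to surfaces}

\begin{lem}\label{two}
Let $M$ be a lattice of rank $2n+1$ and determinant $2\delta$, with $\delta$ odd. Then the generator of $\D(M)_2$ has square $(-1)^n\delta/2$ modulo $2\Z$.
\end{lem}

\pf Over $\Z_2$, the lattice $M$ is the sum of an even unimodular lattice of rank $2n$ and of $\lan2u\ran$, with $u$ a unit. The determinant of the first summand is congruent to $(-1)^n$ modulo $4$. Hence $u\equiv(-1)^n\delta\bmod4$, and the generator has square $u/2$. \qed

\begin{defn}\label{adm}
An \textbf{admissible pair of level $d$} is a positive definite lattice $L$ of rank $21$ together with an isometry $\psi$ of $L$, such that:
\begin{enumerate}
\item $L$ has no roots and $\det L=2dp$;
\item the quadratic forms $\D(L)_d$ and $\D(\lan2dp\ran)_d$ are isomorphic;
\item $\psi$ acts as $1$ on $\D(L)_p$ and as $-1$ on $\D(L)_d$, and $-1$ is not an eigenvalue of $\psi$.
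\end{enumerate}
\end{defn}

\noindent Notice that for $d=1$ and $\psi={\rm id}$ only the first condition has to be checked.

\begin{prop}\label{descent}
Assume that an admissible pair exists. Then for every odd $f$ there is a $K3$ surface over $\F_{p^f}$ which is not liftable.
\end{prop}

\pf Let $(L,\psi)$ be admissible of level $d$, and let $\Z h=\lan2dp\ran$. By Lem.~\ref{two} and condition 2, the forms $\D(L)_{2d}$ and $\D(\Z h)_{2d}$ are isomorphic. We glue $\Z h$ and $L(-1)$ along them. The result is a lattice $N$ of signature $(1,21)$ with
$$
\D(N)=\D(\Z h)_p\op\D(L(-1))_p\cong(\Z/p)^2,\qquad h\in pN^{\vee}.
$$
By condition 3, the isometry $\vphi={\rm id}\op(-\psi)$ is trivial on the glued groups, so it extends to $N$. It acts on $\D(N)$ as a reflection, and $N^{\vphi}=\Z h$.

Let $Y$ be a superspecial surface over $\bar k$. By (a) we can identify $N$ with ${\rm Pic}(Y)$. No class of square $-2$ is orthogonal to $h$. So, after changing the identification by a sign and by an element of the Weyl group, we may assume that $h$ is ample. Then $\vphi$ preserves the ample cone.

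Let $\sigma$ be the $q$-th power automorphism of $\bar k$, and identify the Picard lattice of the conjugate surface $Y^{\sigma}$ with $N$ in the natural way. As $f$ is odd, the period of $Y^{\sigma}$ is the isotropic line different from $K_Y$, that is $\vphi(K_Y)$. By Th.~\ref{torelli} there is a $\sigma$-semilinear automorphism $\Phi$ of $Y$ which acts on $N$ as $\vphi$.

Choose a multiple $n$ of the order of $\vphi$ such that $Y$ has a model $Y_n$ over $\F_{q^n}$ with ${\rm Pic}(Y_n)=N$. This model defines a $\sigma^n$-semilinear automorphism of $Y$ which acts trivially on $N$. By the uniqueness in Th.~\ref{torelli} it coincides with $\Phi^n$. Hence $\Phi$ induces a semilinear action of ${\rm Gal}(\F_{q^n}/\F_q)$ on the projective surface $Y_n$. The quotient is a $K3$ surface $X$ over $\F_q$ with $\bar X=Y$ and ${\rm Pic}(X)=\Z h\subset pN^{\vee}$. By Prop.~\ref{crit} it is not liftable. \qed

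\begin{rem}\normalfont
For $d=1$ and $\psi={\rm id}$, the eigenvalues of Frobenius on $H^2$ are $q$ with multiplicity $1$ and $-q$ with multiplicity $21$. The surface $X$ then has $q^2-20q+1$ rational points.
\end{rem}

\subsection{The primes outside Ogg's list}

\begin{teo}[\cite{Ogg}]\label{ogg}
All supersingular $j$-invariants in characteristic $p$ belong to $\F_p$ if and only if
$$
p\in\{2,3,5,7,11,13,17,19,23,29,31,41,47,59,71\}.
$$
\end{teo}

The next result will be proved in Section 7.

\begin{prop}\label{ternary}
Let $T$ be a positive definite lattice of rank $3$ without roots, such that $\det T\equiv2\bmod4$. Then $T$ embeds isometrically in the Leech lattice.
\end{prop}

\begin{prop}\label{generic}
If $p$ is not in the list of Th.~\ref{ogg}, then there exists an admissible pair of level $1$.
\end{prop}

\pf Let $E$ be a supersingular elliptic curve over $\bar k$ with $j(E)\notin\F_p$. Then $O={\rm End}(E)$ is a maximal order in the quaternion algebra ramified at $p$ and $\infty$ (see e.g.\ \cite{Vo}, Ch.~42). Consider the positive definite lattice
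$$
T=\{x\in O\ :\ {\rm tr}\,x=0,\ p\mid\deg x\},\qquad x\cdot x=\frac2p\deg x.
$$
For a prime $r\neq p$, $T\ot\Z_r$ consists of the $2\times2$ matrices of trace zero, and its determinant is $2$ times a unit. The ring $O\ot\Z_p$ has a basis $1,i,j,ij$, where $i^2\in\Z_p^{\times}$, $j^2=p$ and $ij=-ji$. Then $pi,j,ij$ is an orthogonal basis of $T\ot\Z_p$, whose determinant is therefore $p$ times a unit. Hence $\det T=2p$.

A root of $T$ would be an endomorphism of $E$ of degree $p$. Such an endomorphism is purely inseparable, so it would give $E\cong E^{(p)}$ and $j(E)\in\F_p$. Thus $T$ has no roots, and by Prop.~\ref{ternary} it embeds in the Leech lattice. The embedding is primitive because $2p$ is square-free. So $L=T^{\perp}$ has rank $21$, determinant $2p$ and no roots, and $(L,{\rm id})$ is admissible. \qed

\subsection{The primes $13,19,29,31,41,47,59,71$}

\begin{notation}\label{golay}\normalfont
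Let $\mathcal G\subset\F_2^{24}$ be the Golay code. We set
$$
\Gamma_1=\{x\in\Z^{24}\ :\ x\bmod2\in\mathcal G\},\qquad x\cdot x'=\frac12\sum_ix_ix'_i.
$$
This is the Niemeier lattice with root system $A_1^{24}$. Its roots are the vectors $\pm2e_i$. The group $M_{24}={\rm Aut}(\mathcal G)$ and the changes of sign of the coordinates act on it. For a set $S$ of coordinates, $1_S$ is the characteristic vector of $S$.
\end{notation}

\begin{lem}\label{recipe}
Let $d\in\{5,7\}$, and assume that $-p$ is a square modulo $d$. Let $g\in M_{24}$ have order $d$, let $C$ be a cycle of $g$ of length $d$, and set $t=2\cdot1_C$. Let $u,v\in\Gamma_1$ be $g$-invariant vectors such that $T=\Z t+\Z u+\Z v$ has rank $3$ and determinant $2dp$. Assume that $v$ has no zero coordinate outside the supports of $t$ and $u$. Then there exists an admissible pair of level $d$.
\end{lem}

\pf The sublattice $T$ is primitive, since $2dp$ is square-free. So $L=T^{\perp}$ has determinant $2dp$, and $\D(L)$ is isomorphic to $\D(T)$ with the opposite form. By the last hypothesis $L$ contains none of the vectors $\pm2e_i$.

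A $g$-invariant vector $x$ takes a constant value $x_C$ on $C$, and $t\cdot x=d\,x_C$. Hence $t/d$ generates $\D(T)_d$. Its square is $2/d$, so $\D(L)_d$ has a generator of square $-2/d$. The form $\D(\lan2dp\ran)_d$ has a generator of square $2p/d$. This gives condition 2 of Def.~\ref{adm}.

Let $\psi$ be the composition of $g$ with the change of sign of the coordinates in $C$. On $T$ it acts as the reflection $x\mapsto x-\frac1d(t\cdot x)\,t$. So $\psi$ preserves $T$ and $L$, and it acts as $-1$ on $\D(T)_d$ and as $1$ on $\D(T)_p$. The same is then true for $\D(L)$. As $g$ has odd order, the $(-1)$-eigenspace of $\psi$ on $\Gamma_1\ot\Q$ is $\Q t$. Therefore $-1$ is not an eigenvalue of $\psi$ on $L$. \qed

\begin{prop}\label{sporadic}
An admissible pair exists for $p=13,19,29,31,41,47,59,71$.
\end{prop}

\pf We exhibit the data of Lem.~\ref{recipe}.

\vspace{0.1cm}

\noindent\textit{Level $7$.} An element $g\in M_{24}$ of order $7$ has three fixed points $a_1,a_2,a_3$ and three cycles $C_1,C_2,C_3$ of length $7$. They can be numbered so that the sets $O_i=\{a_i\}\cup C_i$ are octads. Take $C=C_1$ and $u=1_{O_1}$. Let $v$ vanish on $O_1$ and take the values $x_2,y_2,x_3,y_3$ on $a_2,C_2,a_3,C_3$, as in the following table:
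$$
\begin{array}{c|cccccc}
p&13&19&31&41&47&59\\ \hline
(x_2,y_2)&(1,1)&(5,1)&(1,1)&(3,3)&(3,1)&(1,3)\\
(x_3,y_3)&(4,2)&(4,2)&(2,4)&(8,2)&(12,2)&(12,2)\\
-p\bmod7&1&2&4&1&2&4
\end{array}
$$
Since $x_i\equiv y_i\bmod2$, we have $v\in\Gamma_1$. In each column $x_2^2+7y_2^2+x_3^2+7y_3^2=4p$, that is $v^2=2p$. Moreover $t^2=14$, $t\cdot u=7$, $u^2=4$, and $v$ is orthogonal to $t$ and $u$. Hence $\det T=14p$.

\vspace{0.1cm}

\noindent\textit{Level $5$.} An element $g\in M_{24}$ of order $5$ has four fixed points $a_1,...,a_4$ and four cycles $C_1,...,C_4$ of length $5$. The unique octad $O_i$ containing $C_i$ is $g$-invariant, so its other three points are fixed. Two octads meet in an even number of points, so we can choose the numbering in such a way that $O_i=C_i\cup\{a_j:j\neq i\}$. Take $C=C_1$ and $u=1_{O_1}$. Let $v$ take the values $0,1,1,2$ on $C_1,...,C_4$, and on $a_1,...,a_4$ the values
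$$
(2,1,-1,2)\quad\mbox{if }p=29,\qquad\qquad(2,7,-3,-2)\quad\mbox{if }p=71.
$$
Modulo $2$ we have $v=1_{O_2}+1_{O_3}$, so $v\in\Gamma_1$. We find $t^2=10$, $t\cdot u=5$, $u^2=4$, $t\cdot v=0$ and $u\cdot v=1$, while $v^2$ equals $20$ and $48$ respectively. Hence $\det T=15v^2-10$ equals $290$ and $710$. Both $-29$ and $-71$ are squares modulo $5$. \qed

\section{The primes $17$ and $23$}

In this Section we show that the lattice described in Prop.~\ref{structure} does not exist for these two primes. We glue it with a ternary lattice that contains roots, and we study the root system of the resulting Niemeier lattice.

\begin{prop}\label{none}
Let $p=17$ or $p=23$. Then every $K3$ surface over $\F_q$ is liftable.
\end{prop}

\noindent Two lemmas are needed for the proof.

\begin{lem}\label{embed}
Let $L$ and $T$ be positive definite lattices of ranks $21$ and $3$, both of determinant $2dp$. Then every anti-isometry $\D(L)_d\to\D(T)_d$ extends to an anti-isometry $\D(L)\to\D(T)$. Consequently $L$ and $T$ glue to a Niemeier lattice in which $L=T^{\perp}$.
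\end{lem}

\pf The forms $\D(L)_2$ and $\D(T)_2$ are opposite by Lem.~\ref{two}. By Milgram's formula the Gauss sums of $\D(L)$ and $\D(T)$ are complex conjugate, because $21+3\equiv0\bmod8$. So the Gauss sums of $\D(L)_p$ and $\D(T)_p$ are complex conjugate. A non-degenerate quadratic form on $\Z/p$ is determined by its Gauss sum, hence these two forms are opposite. \qed

\begin{lem}\label{weyl}
Let $\Gamma$ be a Niemeier lattice with a sublattice $A_2$. Let $w\in\Gamma\ot\Q$ be such that $r\cdot w$ is a non-zero integer for every root $r$ orthogonal to this sublattice. Then $w^2\geq22$. If the irreducible component of the root system which contains $A_2$ is not of type $A$, then $w^2\geq50$.
\end{lem}

\pf Consider an irreducible root subsystem orthogonal to $A_2$, of rank $n$ and Coxeter number $c$. The projection of $w$ to its span is a regular weight. So its square is at least the square of the Weyl vector, which is $nc(c+1)/12$.

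The root system of $\Gamma$ has rank $24$, and all its components have the same Coxeter number $c$ (\cite{CS}, Ch.~16 and 18). Here $c\geq3$, and $c\geq6$ under the second hypothesis. The component containing $A_2$ has rank at most $c-1$. If $c\leq24$, the other components give
$$
w^2\geq\frac{(25-c)\,c\,(c+1)}{12}.
$$
This is at least $22$ for $3\leq c\leq24$, and at least $50$ for $6\leq c\leq24$. If $c>24$, the root system is $A_{24}$, $D_{24}$, $D_{16}E_8$ or $E_8^3$. In these cases there is a subsystem $A_8$ orthogonal to $A_2$, and so $w^2\geq60$. \qed

\vspace{0.2cm}

\noindent\textbf{Proof of Proposition \ref{none}.} Suppose that $X$ is not liftable, and let $L,d,g,y$ be as in Prop.~\ref{structure}. The condition that $-p$ is a square modulo $d$ leaves three cases.

\vspace{0.1cm}

\noindent\textit{Case $d=1$.} Let $\Z w=\lan6p\ran$, and let $x\in A_2^{\vee}$ have square $2/3$. As $p\equiv2\bmod3$, the vector $x+w/3$ has even square. Adding it to $A_2\op\Z w$ we get a lattice $T$ of determinant $2p$. Let $\Gamma$ be given by Lem.~\ref{embed}. If a root $r$ of $\Gamma$ is orthogonal to $A_2$, then $r\cdot w/3=r\cdot(x+w/3)$ is an integer, and it is not zero because $L$ has no roots. But $(w/3)^2=2p/3<22$, which contradicts Lem.~\ref{weyl}.

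\vspace{0.1cm}

\noindent\textit{Case $d=3$.} Take $T=A_2\op\Z w$ with $w^2=2p$, and $x$ as before. Since $x^2+y^2=2$, we can glue $L$ and $T$ to a Niemeier lattice $\Gamma$ which contains $x+y$. The three vectors $x+g^iy$ are pairwise orthogonal roots. Together with a root $r\in A_2$ such that $r\cdot x=-1$, they form a diagram $D_4$. So the component containing $A_2$ is not of type $A$. As $L$ has no roots, Lem.~\ref{weyl} applies to $w$ and gives $2p\geq50$, a contradiction.

\vspace{0.1cm}

\noindent\textit{Case $d=7$, $p=17$.} Let $P=\Z r_0+\Z s$ with $r_0^2=2$, $r_0\cdot s=1$ and $s^2=4$. Take $T=P\op\Z w$ with $w^2=34$. The vector $t=2s-r_0$ is orthogonal to $r_0$, and $t/7$ is a generator of $\D(P)$ of square $2/7$. Since $y^2=12/7$, we can glue $L$ and $T$ to a Niemeier lattice $\Gamma$ which contains the vectors
$$
r_i=\frac t7+g^iy,\qquad i=1,...,7.
$$
Then $r_0,...,r_7$ are pairwise orthogonal roots, and $2s=r_0+...+r_7$.

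The cyclic group $\D(L)$ of order $238$ has no automorphism of order $7$. So $g$ extends to $\Gamma$ as the identity on $T$. No root is orthogonal to $T$, hence $g$ preserves a Weyl chamber. A connected Dynkin diagram has no automorphism of order $7$, so $g$ acts trivially on every component of the root system that it preserves. It follows that $r_0,...,r_7$ belong to eight different components. Then every root $r$ in the component of $r_1$ satisfies $r\cdot r_1=2\,r\cdot s\in2\Z$, and this forces the component to be $A_1$.

Thus $\Gamma\cong\Gamma_1$, and $g$ permutes the $24$ positive roots as an element of $M_{24}$ of cycle type $1^37^3$. The vector $w$ is $g$-invariant and orthogonal to $r_0,...,r_7$. The other sixteen positive roots are orthogonal to $P$, so none of them is orthogonal to $w$. Writing $w$ in coordinates we obtain
$$
68=2w^2=x_2^2+x_3^2+7(y_2^2+y_3^2)
$$
with non-zero integers $x_2,x_3,y_2,y_3$. Then $y_2^2+y_3^2\in\{2,5,8\}$, and $x_2^2+x_3^2\in\{54,33,12\}$. None of these three numbers is a sum of two squares. \qed

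\section{Proof of the main results}

We now combine the results of the previous Sections.

\vspace{0.2cm}

\noindent\textbf{Proof of Theorem \ref{char}.} This is Prop.~\ref{rankone} together with the first part of Prop.~\ref{structure}. \qed

\vspace{0.2cm}

\noindent\textbf{Proof of Theorem \ref{main}.} If $f$ is even, or if $p\in\{17,23\}$, then every $K3$ surface over $\F_q$ is liftable by Prop.~\ref{rankone} and Prop.~\ref{none}. By Prop.~\ref{crit} the lifting can be chosen projective. For all other primes $p\geq13$ there is an admissible pair, by Prop.~\ref{generic} and Prop.~\ref{sporadic}. So Prop.~\ref{descent} gives the required surface for every odd $f$. \qed

\vspace{0.2cm}

\noindent\textbf{Proof of Corollary \ref{ram}.} If $K/\Q_p$ is unramified this is Th.~\ref{main}. Assume that it is ramified, and let $\pi$ be a uniformizer. Let $X$ be a $K3$ surface over the residue field $k$, and let $\xi\in{\rm Pic}(X)$ be a primitive ample class. It is enough to find an $\mathcal O$-valued point of the deformation space of $(X,\xi)$. This is clear in the first case of Th.~\ref{DO}. In the second case the Morse lemma brings the equation to the form $c+Q(t_1,...,t_{20})$, where $c\in pW(k)$ and $Q$ is a unimodular quadratic form over $W(k)$. Since $k$ is finite, we may assume that $Q=t_1t_2+Q'(t_3,...,t_{20})$. The element $c/\pi$ lies in the maximal ideal of $\mathcal O$, so $(\pi,-c/\pi,0,...,0)$ is the required point. \qed

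\section{Ternary sublattices of the Leech lattice}

In this Section we prove Prop.~\ref{ternary}. We realize the small lattices by explicit vectors in the Barnes-Wall lattice, and then we reduce the general case to them.

We use Not.~\ref{golay}. The vectors of $\Gamma_1$ whose coordinates have sum divisible by $4$ form a sublattice $\Gamma_0$, which is also a sublattice of the Leech lattice. Fix an octad. The vectors of $\Gamma_0$ supported on it form a lattice $E_8(2)$, and those supported on its complement form the Barnes-Wall lattice $B$. The complement can be identified with $\F_2^4$ in such a way that all affine hyperplanes are octads (\cite{CS}, Ch.~4 and 10).

\begin{notation}\normalfont
Let $T$ be as in Prop.~\ref{ternary}. We choose a basis $v_1,v_2,v_3$ which realizes the successive minima of $T$, and we write
$$
v_1^2=2a,\quad v_2^2=2b,\quad v_3^2=2c,\qquad v_2\cdot v_3=\alpha,\quad v_1\cdot v_3=\beta,\quad v_1\cdot v_2=\gamma.
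$$
Then $2\leq a\leq b\leq c$, $|\beta|,|\gamma|\leq a$ and $|\alpha|\leq b$. After changing the signs of the $v_i$, either $\alpha,\beta,\gamma\geq0$ (the \textit{positive case}) or $\alpha,\beta,\gamma<0$ (the \textit{negative case}). In the negative case the inequality $(v_1+v_2+v_3)^2\geq v_3^2$ reads
\begin{equation}\label{neg}
|\alpha|+|\beta|+|\gamma|\leq a+b.
\end{equation}
The hypothesis $\det T\equiv2\bmod4$ means that
\begin{equation}\label{odd}
\alpha\beta\gamma+a\alpha+b\beta+c\gamma\quad\mbox{is odd}.
\end{equation}
We say that $T$ is \textit{small} if $c\leq3$, or if $(a,b,c)$ is $(3,4,4)$ or $(4,4,4)$.
\end{notation}

\begin{lem}\label{small}
If $T$ is small, then it embeds isometrically in $B$.
\end{lem}

\pf Take three independent affine hyperplanes $H_1,H_2,H_3\subset\F_2^4$. They divide the sixteen coordinates into eight cells of two elements. For $S\subset\{1,2,3\}$, the cell $Z_S$ consists of the coordinates which lie in $H_i$ exactly for $i\in S$. We look for vectors $x_1,x_2,x_3$ such that $x_i$ has entries $\pm1$ on $H_i$. Outside $H_i$, the three vectors are to have respectively $a-2$, $b-2$ and $c-2$ entries $\pm2$, which we call \textit{extra entries}, and zeros elsewhere. Then $x_i^2=v_i^2$.

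The condition that the coordinates of $x_i$ have sum divisible by $4$ can be arranged at the end. Indeed, let us change the sign of one coordinate of $Z_{\{i\}}$ in all three vectors. This preserves the scalar products, and modulo $4$ it changes the sum of $x_i$ by $2$ and leaves the other two sums unchanged. So we only have to obtain the triple $(\alpha,\beta,\gamma)$ of scalar products.

We first disregard the extra entries. The cell $Z_{\{i,j\}}$ contributes to $x_i\cdot x_j$ any chosen element of $\{-1,0,1\}$, and it does not affect the other products. The cell $Z_{\{1,2,3\}}$ can contribute $1$ to all three products, if we take the entries $(1,1)$ in each vector. It can also contribute $\pm1$ to one chosen product and $0$ to the other two, if we take the entries $(1,1)$, $\pm(1,1)$ and $(1,-1)$. In this way we obtain all the triples of the following two kinds:
\begin{description}
\item[(I)] all three terms lie in $\{0,1,2\}$;
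\item[(II)] one term has absolute value at most $2$, and the other two have absolute value at most $1$.
\end{description}
Next we place the extra entries, at pairwise distinct coordinates. An extra entry in $Z_{\emptyset}$ changes no product. An extra entry of $x_i$ in $Z_{\{j\}}$ changes only $x_i\cdot x_j$, by $+1$ or $-1$ as we wish.

\vspace{0.1cm}

\noindent\textit{Case $a=b=2$.} There is at most one extra entry, and we put it in $Z_{\emptyset}$. The triple $(\alpha,\beta,\gamma)$ is of kind (I) in the positive case, and of kind (II) in the negative case by \eqref{neg}.

\vspace{0.1cm}

\noindent\textit{Case $(a,b,c)=(2,3,3)$.} We put the extra entry of $x_2$ in $Z_{\emptyset}$, and that of $x_3$ in $Z_{\emptyset}$ or in $Z_{\{2\}}$. So we are free to change $\alpha$ by $0$ or $\pm1$. In the positive case this leads to a triple of kind (I). In the negative case one of $\beta,\gamma$ equals $-1$, by \eqref{odd}. If the other one is also $-1$ then $\alpha\geq-3$, and if it is $-2$ then $\alpha\geq-2$ by \eqref{neg}. In both cases $(\alpha+1,\beta,\gamma)$ is of kind (II).

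\vspace{0.1cm}

\noindent In the remaining cases we put the extra entries of $x_1,x_2,x_3$ in $Z_{\{2\}},Z_{\{3\}},Z_{\{1\}}$. They then modify $\gamma,\alpha,\beta$ respectively.

\vspace{0.1cm}

\noindent\textit{Case $(a,b,c)=(3,3,3)$.} Each term has to be changed by $\pm1$. In the positive case the terms lie in $\{0,...,3\}$, and we can reach a triple of kind (I). In the negative case $(\alpha+1,\beta+1,\gamma+1)$ is of kind (II), by \eqref{neg}.

\vspace{0.1cm}

\noindent\textit{Case $(a,b,c)=(3,4,4)$ or $(4,4,4)$.} By \eqref{odd}, $\alpha$ is odd if $a=3$, and all three terms are odd if $a=4$. So they all have absolute value at most $3$. We can change $\alpha$ and $\beta$ by $0$ or $\pm2$, and thus bring them into $\{-1,0,1\}$. The term $\gamma$ is changed by $\pm1$ if $a=3$, and by $0$ or $\pm2$ if $a=4$. In both cases it can be brought into $\{-2,...,2\}$, and we reach a triple of kind (II). \qed

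\begin{lem}\label{reduce}
Assume that $T$ is not small, and let $z:T\to\Z$ be the coefficient of $v_3$. Then the form $x^2-4z(x)^2$ defines a positive definite lattice $T'$ without roots, such that $\det T'<\det T$ and $\det T'\equiv2\bmod4$.
\end{lem}

\pf The vector $v_3$ is a shortest one in its class modulo $\Z v_1+\Z v_2$. So its projection to the plane spanned by $v_1$ and $v_2$ has square at most $(v_1^2+v_2^2)/4$. Let $\delta$ be the square of the distance of $v_3$ from this plane. Since $T$ is not small, either $c\geq5$, or $c=4$ and $a+b\leq6$. Hence
$$
\delta\geq2c-\frac{a+b}2\geq5.
$$
Let $x\in T$ be non-zero. If $z(x)=0$, its square is unchanged. If $|z(x)|=1$, its new square is at least $2c-4\geq4$. If $|z(x)|\geq2$, its new square is at least $(\delta-4)z(x)^2\geq4$. Finally $\det T'=\det T-4(4ab-\gamma^2)$. \qed

\vspace{0.2cm}

\noindent\textbf{Proof of Proposition \ref{ternary}.} After applying Lem.~\ref{reduce} finitely many times we reach a small lattice. So by Lem.~\ref{small} there are a linear map $\iota_1:T\to B$ and linear forms $z_1,...,z_n:T\to\Z$ such that
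$$
x^2=\iota_1(x)^2+4\sum_jz_j(x)^2\qquad\mbox{for all }x\in T.
$$
The form $2\sum_jz_j(x)^2$ is even and positive semi-definite. Modulo its radical it defines a positive definite lattice of rank at most $3$, and every such lattice embeds in $E_8$ (\cite{Ni2}, Th.~1.12.4). Hence there is a linear map $\iota_2:T\to E_8(2)$ with $\iota_2(x)^2=4\sum_jz_j(x)^2$. Then $\iota_1+\iota_2$ is an isometric embedding of $T$ in $B\op E_8(2)$, which is contained in the Leech lattice. \qed

\end{document}
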